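\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\SA}{{\mathcal{A}}}
\newcommand{\SG}{{\mathcal{G}}}
\newcommand{\SK}{{\mathcal{K}}}
\newcommand{\SO}{{\mathcal{O}}}
\newcommand{\SP}{{\mathcal{P}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\too}{\longrightarrow}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\KO}{\operatorname{KO}}
\newcommand{\KU}{\operatorname{KU}}
\newcommand{\orth}{\operatorname{O}(r)}
\newcommand{\sor}{\operatorname{SO}(r)}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
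\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\title[Topology of moduli of orthogonal bundles]
{Isotropic sections and the homotopy type of the moduli of orthogonal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an Oka principle for orthogonal bundles on $\PP^n$: on every
$C^\infty$ orthogonal bundle of rank $r\geq 4^{n+3}$, the holomorphic
structures form a nonempty, weakly contractible space. Hence the moduli
stack of orthogonal bundles has the homotopy type of the space of
continuous maps from $\PP^n$ to $B\orth$. This is deduced from a
cancellation theorem valid on every smooth complex projective variety of
dimension $n$, for which an exponential bound on the rank is necessary.
As an application, we show that the moduli of stable orthogonal bundles
on $\PP^n$ carry all the homology of the mapping space, in a range of
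degrees that grows with the second Chern class along explicit sequences
of topological types.
\end{abstract}

\maketitle

Consider a connected complex projective manifold $X$ of dimension $n$
and a reductive group $G$. When $n=1$, the holomorphic structures on a
$C^\infty$ principal $G$-bundle form an affine space. The stack
$\Bun_G(X)$ of all $G$-bundles then has the homotopy type of the space
$\Map(X,BG)$ of continuous maps, and this is the starting point of the
work of Atiyah and Bott \cite{A-B} on the cohomology of moduli spaces.
When $n>1$, a holomorphic structure has to solve the nonlinear equation
$\bar\partial^2=0$. The space of solutions is in general singular, and
it can be empty or disconnected.

This article deals with \textit{orthogonal bundles}, that is, vector
bundles with a symmetric bilinear form which is nondegenerate on every
fiber. G\'omez and Sols \cite{G-S} constructed projective moduli spaces
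for them in any dimension. Their construction leaves open which
topological types occur, which bundles can be deformed into each other,
and what the topology of the moduli is.

We answer these three questions for the stack of orthogonal bundles on
$\PP^n$, when the rank $r$ is at least $4^{n+3}$. The natural map
$$
\Bun_{\orth}(\PP^n)\too \Map(\PP^n,B\orth)
$$
is a weak homotopy equivalence (theorem \ref{oka}). There is no
condition on the characteristic classes and no restriction to a range
of degrees. On any cellular variety, for instance a flag or toric
variety, we obtain a bijection on connected components and an
isomorphism on homology away from the prime $2$.

The main step holds on every $X$. In the same range of ranks, adding a
fixed orthogonal bundle does not change the homotopy type of the space
of holomorphic structures (theorem \ref{cancel}). Topology would
suggest a bound on $r$ linear in $n$, but Pfister forms show that
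cancellation can fail for $r=2^n-2$.

For stable bundles, the model is the theorem of Atiyah and Jones
\cite{A-J} that the instantons of large charge on $S^4$ carry all the
homology of low degree of the mapping space. Taubes \cite{Ta} extended
it to four-manifolds. We prove a statement of this kind for the moduli
spaces of \cite{G-S} on $\PP^n$, for every $n\geq2$ (theorem
\ref{stable}). We do not prove the corresponding injectivity, and we do
not claim that the bound on $r$ is optimal for $\PP^n$.

Several related results are known. If the rank is allowed to grow
without bound and there is no form, one obtains the semi-topological
$K$-theory of Friedlander and Walker \cite{F-W}, which Gross \cite{Gr}
used to compute the homology of stacks of complexes. In fixed rank,
deformations between unstable rank two bundles on $\PP^2$ were studied
by Str\o mme \cite{St} and by Asok, Kebekus and Wendt \cite{A-K-W}. An
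identification with $\Map(X,BG)$ is stated for all $X$ and $G$ in
\cite{A-N}, where the moduli stack is treated as a topological mapping
stack. For holomorphic bundles it cannot hold in that generality, as
the example in section \ref{seccancel} shows.

Our tool is the space of isotropic line subbundles of very negative
degree in a given orthogonal bundle. We show that a natural open part
of it approximates its topological counterpart (theorem \ref{segal}).
This is a theorem of the type proved by Segal \cite{Se} and Mostovoy
\cite{Mo} for maps to projective space, and we reduce it to Aumonier's
theorem on sections of vector bundles \cite{Au}. The reduction needs a
dimension estimate (lemma \ref{estimate}), obtained by stratifying
linear functionals by rank as in the circle method. See \cite{Mi} for
the circle method applied to morphisms from projective spaces to
hypersurfaces. The passage from $E$ to $L^\perp/L$, for $L$ isotropic,
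is the hyperbolic reduction studied in \cite{Ku}.

The results are stated in section \ref{secstructures}. Sections
\ref{secfree} and \ref{secsegal} study isotropic sections. Cancellation
is proved in section \ref{seccancel} and the Oka principle in section
\ref{secoka}. Stable bundles are treated in section \ref{secstable}.

\medskip
\noindent\textbf{Notation.}
We assume $n\geq2$, fix a very ample $\SO(1)$ on $X$, and put
$$
S_a=H^0(X,\SO(a)),\qquad k=4^{n+1}+2 .
$$
Note that $6n\leq k$ and $12k\leq 4^{n+3}$. Bilinear forms are written
$\langle\,,\rangle$, and $q(v)=\langle v,v\rangle$. The hyperbolic
bundle of a vector bundle $L$ is $H(L)=L\oplus L^\vee$. If $W$ is
orthogonal, then $W\oplus W\cong H(W)$, because $-1$ is a square. A
subbundle has locally free quotient. Regularity is meant in the sense
of Castelnuovo and Mumford. A map is $m$-connected if its homotopy
fibers are $(m-1)$-connected. The letter $K$ denotes a compact
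polyhedron.

\section{Holomorphic structures on orthogonal bundles}
\label{secstructures}

Let $V$ be a $C^\infty$ complex orthogonal bundle of rank $r$ on $X$.
Up to isomorphism, this is the same as a real vector bundle of rank
$r$. Let $\SG(V)$ be its group of $C^\infty$ isometries.

\begin{definition}
The space $\SA(V)$ consists of the integrable $\bar\partial$-operators
on $V$ for which the form is holomorphic, with the $C^\infty$ topology.
A family of orthogonal bundles over $K$ is given locally by continuous
maps to $\SA(V)$, glued by continuous maps to $\SG(V)$. Two families
are concordant if they are the ends of a family over $K\times[0,1]$.
\end{definition}

By elliptic theory, the dimensions of cohomology groups are upper
semicontinuous in a family $(E_s)_{s\in K}$. So the regularity of $E_s$
is bounded, and for $e\gg0$ the spaces $H^0(E_s(e))$ form a vector
bundle on $K$ which generates the family. Repeating this for the
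kernel, we present the family by a matrix of constant rank whose
entries are polynomials with coefficients in the ring $C(K)$ of
continuous complex functions. In this way, families over $K$ are the
same as algebraic orthogonal bundles on $X_{C(K)}=X\times\Spec C(K)$.
In particular they are pulled back from families over schemes of finite
type.

It follows that the homotopy type of the stack $\Bun_{\orth}(X)$ is the
disjoint union of the Borel constructions $\SA(V)_{h\SG(V)}$. The space
$B\SG(V)$ is the component $\Map(X,B\orth)_V$ of the mapping space
\cite[\S2]{A-B}, so there is a fibration
\begin{equation}
\label{fibration}
\SA(V)\too \Bun_{\orth}(X)_V\too \Map(X,B\orth)_V .
\end{equation}

We say that $X$ is cellular if it has a filtration by closed subsets
whose successive differences are affine spaces.

\begin{theorem}[Oka principle]
\label{oka}
Let $V$ have rank $r\geq4^{n+3}$.
\begin{enumerate}
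\item If $X=\PP^n$, then $\SA(V)$ is nonempty and weakly contractible.
\item If $X$ is cellular, then $\SA(V)$ is nonempty and path connected,
and all its homotopy groups are abelian and killed by $2$.
\end{enumerate}
\end{theorem}

An orientation of $V$, that is, a trivialization of $\det V$ compatible
with the form, is holomorphic for every point of $\SA(V)$. Hence
(\ref{fibration}) also holds for $\sor$. Rationally $B\sor$ is a
product of Eilenberg--MacLane spaces, and we obtain the following.

\begin{corollary}
Let $G$ be $\orth$ or $\sor$, with $r\geq4^{n+3}$. The map
$\Bun_G(X)\to\Map(X,BG)$ is a weak equivalence if $X=\PP^n$. If $X$ is
cellular, it is bijective on components and on homology with
coefficients in $\ZZ[1/2]$. In both cases, the rational cohomology of
each component of $\Bun_{\sor}(X)$ is the polynomial ring on the
K\"unneth components of positive degree of the classes $p_i$ with
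$2i<r$ and, if $r$ is even, of the Euler class of the universal bundle.
\end{corollary}

\begin{theorem}[Cancellation]
\label{cancel}
Let $X$ be arbitrary, let $V$ have rank $r\geq4^{n+3}$, and let $W$ be
a holomorphic orthogonal bundle. Then
$$
\SA(V)\too\SA(V\oplus W),\qquad E\longmapsto E\oplus W,
$$
is a weak homotopy equivalence. In particular, if the target is
nonempty then so is the source.
\end{theorem}

As in \cite{G-S}, an orthogonal bundle is slope-stable if its nonzero
isotropic subsheaves have negative degree. For $r>2n$ there is a
$C^\infty$ orthogonal bundle $V_e$ of rank $r$, unique up to
isomorphism, with
$$
V_e\oplus H(\SO(-e))\cong V\oplus H(\SO).
$$
It has $c_2(V_e)=c_2(V)+e^2c_1(\SO(1))^2$.

\begin{theorem}
\label{stable}
Let $V$ have rank $r\geq4^{n+3}$, and let $\Bun^s(V_e)$ be the stack of
slope-stable orthogonal bundles of type $V_e$.
\begin{enumerate}
\item For any $X$, if $\SA(V)$ is nonempty, then $\Bun^s(V_e)$ is
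nonempty for $e\gg0$.
\item Let $X=\PP^n$ and fix $m$. For $e\gg0$ there is a component of
$\Bun^s(V_e)$ whose map to $\Map(\PP^n,B\orth)_{V_e}$ is surjective on
homotopy groups and on integral homology in degrees at most $m$.
\end{enumerate}
\end{theorem}

Stable bundles have finite automorphism groups. So in (2) the rational
cohomology of the mapping space injects, up to degree $m$, into that of
the corresponding open subscheme of the moduli space of \cite{G-S}.

We end this section with two elementary tools. An extension of
holomorphic bundles is joined to the direct sum by a path of
holomorphic structures. The orthogonal version is as follows.

\begin{lemma}
\label{split}
Let $L$ be a holomorphic bundle and $V=V'\oplus H(L)$. The subspace of
$\SA(V)$ where the inclusion $L\to V$ is holomorphic deformation
retracts onto $\SA(V')\oplus H(L)$. The retraction sends $E$ to
$(L^\perp/L)\oplus H(L)$.
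\end{lemma}

\begin{proof}
These operators are block triangular for $L\oplus V'\oplus L^\vee$.
Conjugation by the isometry $(t,1,t^{-1})$ multiplies the off-diagonal
blocks by $t$ or $t^2$. Let $t$ go from $1$ to $0$.
\end{proof}

Every $C^\infty$ isotropic embedding $L\to V$ extends to such a
decomposition of $V$.

A map is a \textit{microfibration} if, for every homotopy of a disc in
the base, a lift at time $0$ extends for some positive time. The
restriction of a fibration to an open subset is an example.

\begin{lemma}
\label{micro}
Let $Z\to U$ be a map over $B$. Assume that $Z\to B$ is a
microfibration and that $U$ is open in the total space of a Serre
fibration over $B$. If $Z_b\to U_b$ is $m$-connected for all $b\in B$,
then $Z\to U$ is $m$-connected.
\end{lemma}

\begin{proof}
Let $Z'\simeq Z$ be the space of pairs $(z,\gamma)$, where $\gamma$ is a
path in a fiber $U_b$ starting at the image of $z$. The endpoint map
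$Z'\to U$ is a microfibration. Indeed, lift first the point $z$ for a
short time, and then lift the path, with prescribed ends, in the
ambient fibration. For a short time it stays in $U$. The fibers of
$Z'\to U$ are $(m-1)$-connected, and a microfibration with this
property is $m$-connected \cite[prop. 2.6]{G-R}.
\end{proof}

\section{Free isotropic sections}
\label{secfree}

For $\alpha=(\alpha_1,\ldots,\alpha_k)\in S_a^k$, let
$\mu_\alpha:S_b^k\to S_{a+b}$ send $\beta$ to $\sum\alpha_i\beta_i$. In
the next lemma it is essential that $k$ depends only on $n$, while $N$
is arbitrary.

\begin{lemma}
\label{estimate}
Fix $c$ and $N$. Let $a$ and $b$ be sufficiently large, with
$|a-b|\leq c$. For every $d\geq1$, the tuples $\alpha$ without common
zero on $X$ for which $\mu_\alpha$ has corank at least $d$ form a subset
of codimension at least $d+N$ in $S_a^k$.
\end{lemma}

\begin{proof}
Embed $X$ in $\PP^\nu$, $\nu=2n+1$, by sections of $\SO(1)$. Let $T_a$
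be the space of forms of degree $a$ on $\PP^\nu$, and let
$t_a=\dim T_a$. In large degree $T_a\to S_a$ is surjective. A functional
$\lambda\in T_{a+b}^\vee$ defines a pairing $T_a\times T_b\to\CC$. Let
$\rho$ be its rank, and let $I\subset T_a$ and $J\subset T_b$ be its
kernels. Both have codimension $\rho$.

\medskip
\noindent\textbf{Step 1.} \textit{The functionals of rank $\rho$ form a
variety of dimension at most $(k-1)\rho$.}

The tangent vectors at $\lambda$ to this determinantal variety vanish
on $IJ\subset T_{a+b}$, so it is enough to bound $\codim IJ$. Fix a
monomial order. Let $A$ be the set of the $\rho$ exponents of degree
$a$ which are not initial exponents of elements of $I$, and define $B$
in the same way from $J$. Give to a pair of exponents $(u,w)$ of
degrees $(a,b)$ the weight
$$
\omega(u,w)=\binom{a+b}{a}^{-1}\prod_{i=0}^{\nu}\binom{u_i+w_i}{u_i}.
$$
By Vandermonde's identity, the pairs with a given sum have total weight
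$1$. Expanding $\prod_i(1-x)^{-u_i-1}=(1-x)^{-a-\nu-1}$, we see that the
pairs with a given $u$ have total weight
$\binom{a+b+\nu}{b}/\binom{a+b}{a}=t_{a+b}/t_a$. Likewise, those with a
given $w$ have total weight $t_{a+b}/t_b$. If $z$ is not an initial
exponent of $IJ$, then every pair with sum $z$ has $u\in A$ or
$w\in B$. Therefore
$$
\codim IJ\;\leq\;\rho\Big(\frac{t_{a+b}}{t_a}+\frac{t_{a+b}}{t_b}\Big).
$$
The last factor tends to $2^{\nu+1}=k-2$.

\medskip
\noindent\textbf{Step 2.} \textit{If $\alpha$ has no common zero and
$0\neq\lambda\in S_{a+b}^\vee$ satisfies $\lambda\circ\mu_\alpha=0$, then
$\rho>\min(a,b)$.}

The space $I$ contains lifts of the $\alpha_i$ and the equations of $X$
of degree $a$, so it has no base point on $\PP^\nu$. Let $f$ be the
Hilbert function of the quotient of the polynomial ring by the ideal
generated by $I$. It is eventually zero, and $f(a)=\rho$. Suppose that
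$\rho\leq\min(a,b)$. Macaulay's bound shows that $f$ does not increase
from degree $a$ on. Gotzmann's persistence theorem shows that, if two
consecutive values in this range agree, then $f$ is constant from there
on \cite[\S\S4.2, 4.3]{B-H}. So $f$ decreases strictly until it
vanishes, and $f(a+b)=0$. This is impossible, since $\lambda$ kills
$IT_b$.

\medskip
Now $\lambda\circ\mu_\alpha=0$ imposes $k\rho$ independent linear
conditions on $\alpha$. By the two steps, the pairs $(\alpha,\lambda)$
as in step 2 form a set of dimension at most $\dim S_a^k-\min(a,b)$. Its
fiber over a tuple of corank at least $d$ has dimension at least $d$.
It is enough to take $\min(a,b)\geq N$.
\end{proof}

Let $E$ be a holomorphic orthogonal bundle. A nowhere zero isotropic
section $v$ of $E(e)$ defines an isotropic subbundle
$\SO(-e)\subset E$. We write $v^\perp$ for its perpendicular, so that
\begin{equation}
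\label{perp}
0\too v^\perp\too E\too\SO(e)\too0 ,
\end{equation}
and we write $v^\perp/v$ for the reduction, which is an orthogonal
bundle of rank $\rk E-2$.

\begin{definition}
Let $N\geq1$. A nowhere zero isotropic section $v\in H^0(E(e))$ is
$N$-free if $v^\perp(e-N)$ is $0$-regular. The set of $N$-free sections
is denoted $Z_e^N(E)$.
\end{definition}

This condition is open, also in families. It implies that
$H^1(v^\perp(e))=0$, so the differential of $q:H^0(E(e))\to S_{2e}$ at
$v$ is surjective. Hence $Z_e^N(E)$ is a manifold of pure dimension
$h^0(E(e))-\dim S_{2e}$, with tangent space $H^0(v^\perp(e))$. By the
implicit function theorem, $v$ extends to the nearby members of any
family.

The bundle $v^\perp(e)$ is the tensor product of a globally generated
bundle with $\SO(N)$, so it is $N$-jet ample. In particular, evaluation
at any $N$ distinct points is a submersion from $Z_e^N(E)$ to the
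product of the cones of nonzero isotropic vectors.

\begin{lemma}
\label{inside}
Let $\Theta\subset E$ be an isotropic subbundle of rank at least $k+n$.
For every $N$ and $e\gg0$, there is an $N$-free section in
$H^0(\Theta(e))$.
\end{lemma}

\begin{proof}
For $l\gg0$, a general map $L=\SO(-l)^k\to\Theta$ is the inclusion of a
subbundle. Let $v\in H^0(L(e))=S_{e-l}^k$ be general, so that it has no
zeros. For $e\gg0$ both maps
$$
H^0(E(e-N-1))\too H^0(L^\vee(e-N-1))\too S_{2e-N-1}
$$
are surjective, the first by Serre vanishing and the second by lemma
\ref{estimate}. By (\ref{perp}) and Serre vanishing,
$H^i(v^\perp(e-N-i))=0$ for all $i>0$.
\end{proof}

\begin{lemma}
\label{exist}
If $\rk E\geq k$, then $E$ has an isotropic subbundle of the form
$\SO(-e)$. If $\rk E\geq4k$, then $Z_e^N(E)$ is nonempty for every $N$
and $e\gg0$.
\end{lemma}

\begin{proof}
Put $t=2^n+1$, so that $k\geq(2n+1)t+n$. By the Tsen--Lang theorem, a
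quadratic form of rank $t$ over $\CC(X)$ is isotropic. Panin and
Pimenov \cite{P-P} proved that a nondegenerate form over a regular
semilocal domain containing $\CC$ has a unimodular isotropic vector if
it is isotropic over the fraction field.

We construct mutually orthogonal subbundles $B_0,\ldots,B_n$ of rank
$t$, whose sum is direct on every fiber, and isotropic sections $v_j$
of twists of $B_j$. We require that any $i$ of the $v_j$ have common
zero locus of codimension at least $i$.

Suppose this is done for the indices less than $j$, and let $B$ be the
sum of the subbundles obtained. Choose a point on each irreducible
component of the common zero locus of each subset of the sections
obtained, including the empty subset. On every fiber, both the map
$B^\perp\to E/B$ and the form on $B^\perp$ have rank at least
$\rk E-2nt\geq t+n$. So for $a\gg0$ a general map
$B_j=\SO(-a)^t\to B^\perp$ embeds $B_j$ in $E/B$ as a subbundle, and the
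form on $B_j$ is nondegenerate at the chosen points. The two theorems
above give an isotropic section $v_j$ of a twist of $B_j$ which is
nonzero at these points. This completes the induction.

Take $v=\sum f_jv_j$, where the $f_j$ are general forms of suitable
large degrees. It is isotropic. It has no zeros, because on the locus
where $i$ given sections $v_j$ vanish, the other $n+1-i$ forms have no
common zero.

If $\rk E\geq4k$, repeat this on $k+n$ successive reductions. We obtain
an isotropic subbundle of rank $k+n$, and lemma \ref{inside} applies.
\end{proof}

\begin{lemma}
\label{charts}
Let $r=\rk E\geq7k$. For every $M$ there are isotropic subbundles
$L_1,\ldots,L_M$ of $E$, isomorphic to $\SO(-l)^k$ for some $l$, such
that on every fiber
\begin{enumerate}
\item the pairing of $L_i$ with $L_j$ has rank at least $n+3$ for
$i\neq j$;
\item no nonzero isotropic vector is orthogonal to $n+r$ of the $L_i$.
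\end{enumerate}
They extend, with these properties, to the nearby members of any
family containing $E$.
\end{lemma}

\begin{proof}
By lemma \ref{exist} we can choose $1$-free sections in $k+n$
successive reductions of $E$. They define an isotropic subbundle
$\Theta$. For $l\gg0$, choose a subbundle $\SO(-l)^k\subset\Theta$. All
these choices extend to nearby members of a family. The nearby choices
on $E$ itself form a complex manifold $P$, which is a tower of
submersions. At each step, evaluation at a point $x$ is a submersion.
Hence so is the map from $P$ to the Grassmannian of isotropic
$k$-planes in $E_x$.

Fix an isotropic $k$-plane $L'\subset E_x$. The planes $L$ meeting $L'$
nontrivially have codimension $r-2k>n$. If $L\cap L'=0$, then
$L^\perp\to L'^\vee$ is surjective, so the matrix of the pairing depends
submersively on a frame of $L$. Among these planes, those for which the
pairing has rank at most $n+2$ have codimension $(k-n-2)^2>n$. Thus (1)
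holds if the $L_i$ are chosen one after another, general in $P$.

The bundle of isotropic lines has dimension $n+r-2$. A general new
$L_i$ is not orthogonal to any of finitely many given isotropic lines.
So it lowers the dimension of the locus of lines orthogonal to any set
of earlier subbundles. This gives (2). Both conditions are open, since
$X$ is compact.
\end{proof}

\section{The space of isotropic sections}
\label{secsegal}

Let $Q\subset E(e)$ be the bundle of nonzero isotropic vectors, and let
$\Gamma_e(E)$ be its space of $C^\infty$ sections. This space depends
only on the underlying $C^\infty$ bundle. The fiber of $Q$ has the
homotopy type of the Stiefel manifold of $2$-frames in $\mathbb{R}^r$,
so $\Gamma_e(E)$ is nonempty and connected if $r\geq2n+3$. For a family
over $K$, let $Z_K$ and $\Gamma_K$ be the spaces over $K$ with fibers
$Z_e^N(E_s)$ and $\Gamma_e(E_s)$.

\begin{theorem}
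\label{segal}
Fix $N\geq2$ and a family over $K$ of orthogonal bundles of rank
$r\geq7k$. For $e\gg0$ the inclusion $Z_K\to\Gamma_K$ is $N$-connected,
and so is its restriction to the fibers over each point of $K$.
\end{theorem}

We will use the following case of the main theorem of \cite{Au}.

\begin{theorem}[Aumonier]
\label{linear}
Let $F$ be an $N$-jet ample vector bundle on $X$. Let $Y\subset F$ be
the complement of a closed real semialgebraic subset of real
codimension at least $2n+4$. Then the inclusion of the holomorphic
sections with values in $Y$ into the $C^\infty$ ones is $N$-connected.
\end{theorem}

The statement in \cite{Au} is an isomorphism on integral homology in
degrees less than $3N+2$, with continuous sections as target. This
gives the version above, because $C^\infty$ and continuous sections
have the same weak homotopy type, and both spaces are simply connected
by transversality.

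\begin{proof}[Proof of theorem \ref{segal}]
The map $\Gamma_K\to K$ is a fiber bundle, and $Z_K\to K$ is a
microfibration. Indeed, to move $v$ from $s$ to a nearby $s'$, project
it to $H^0(E_{s'}(e))$ and add the unique small vector, normal to
$\ker dq$ for a Hermitian metric, which makes it isotropic. By lemma
\ref{micro}, it is enough to treat a single $E=E_s$, with a bound on
$e$ which is locally uniform in $s$. We write $Z=Z_e^N(E)$ and
$\Gamma=\Gamma_e(E)$.

Apply lemma \ref{charts} with $M=N(n+r)$. The conditions on $e$ used
below come from lemma \ref{estimate} and from Serre vanishing for
$\SO$, $E$ and the $L_i^\perp$, so they are locally uniform. Let
$\alpha_i:E(e)\to L_i^\vee(e)$ be given by the form. Let $Z_i\subset Z$
and $\Gamma_i\subset\Gamma$ be the open sets where $\alpha_i(v)$ has no
zeros. For a nonempty set $I$ of indices, put
$Z_I=\bigcap_{i\in I}Z_i$ and $\Gamma_I=\bigcap_{i\in I}\Gamma_i$.

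\medskip
\noindent\textbf{Step 1.} \textit{It is enough to prove that each
$Z_I\to\Gamma_I$ is $N$-connected.}

In that case $\bigcup Z_i\to\bigcup\Gamma_i$ is $N$-connected, by gluing
along open covers \cite[\S6.7]{tD}. The locus $\Delta\subset Q$ where
some $\alpha_i$ vanishes has codimension at least $k-1>n$. By lemma
\ref{charts}(2), a section outside $\bigcup\Gamma_i$ meets $\Delta$ over
at least $N$ distinct points. Evaluation at $N$ points is a submersion
on $Z$, so the complement of $\bigcup Z_i$ has complex codimension at
least $N$. In the same way, by multijet transversality, a general
family of $C^\infty$ sections with fewer than $2N$ real parameters lies
in $\bigcup\Gamma_i$. So $\bigcup Z_i\to Z$ and
$\bigcup\Gamma_i\to\Gamma$ are $N$-connected, and the claim follows.

\medskip
\noindent\textbf{Step 2.} \textit{We replace the quadric by an open
set.}

Renumber so that $1\in I$, and write $L=L_1=\SO(-l)^k$ and
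$\alpha=\alpha_1$. Let $Y\subset E(e)$ be the set where $\alpha\neq0$.
Since $L$ is isotropic,
\begin{equation}
\label{affine}
q(y+\beta)=q(y)+2\langle\alpha(y),\beta\rangle
\qquad\text{for }\beta\in L(e).
\end{equation}
So each coset of $L(e)$ in a fiber of $Y$ meets $Q$ in an affine
hyperplane. Let $\pi:Y\to Y\cap Q$ be the orthogonal projection onto
this hyperplane within each coset, for the standard Hermitian metric on
$\CC^k$. It is semialgebraic. Put
$$
Y_I=\{y\in Y:\ \alpha_i(\pi(y))\neq0\text{ for all }i\in I\}.
$$
The segments from $y$ to $\pi(y)$ retract $Y_I$ onto $Y_I\cap Q$,
preserving the cosets. In particular, $\Gamma_I$ is a deformation
retract of the space $\Gamma(Y_I)$ of $C^\infty$ sections of $Y_I$.

By lemma \ref{charts}(1), for $i\neq1$ the affine map $\alpha_i$ has
rank at least $n+2$ on each of the hyperplanes. So the complement of
$Y_I$ has real codimension at least $2n+4$ in each hyperplane, in each
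coset contained in $Y$, and in $E(e)$. Let $U_I\subset H^0(E(e))$ be
the set of sections with values in $Y_I$. By theorem \ref{linear},
$U_I\to\Gamma(Y_I)$ is $N$-connected.

\medskip
\noindent\textbf{Step 3.} \textit{We discard subsets of large
codimension.}

Call $\sigma\in H^0(L^\vee(e))=S_{e+l}^k$ \textit{good} if it has no
zeros and $\mu_\sigma:H^0(L(e-N-1))\to S_{2e-N-1}$ is surjective. In
that case, let $\SK_\sigma$ be the kernel of $\sigma:L\to\SO(e)$. Then
$\SK_\sigma(e-N)$ is $0$-regular. Hence $\SK_\sigma(e)$ is $N$-jet
ample, and $\mu_\sigma:H^0(L(e))\to S_{2e}$ is surjective.

Let $U'\subset U_I$ and $Z'\subset Z_I$ be the open sets where
$\alpha(v)$ is good. By (\ref{perp}), an isotropic section with
$\alpha(v)$ good is $N$-free. So $Z'$ is the set of all isotropic
sections in $U'$. The map $H^0(E(e))\to H^0(L^\vee(e))$ is surjective,
so by lemma \ref{estimate} the complement of $U'$ in $U_I$ has
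codimension at least $N$.

The same holds for $Z'$ in $Z_I$. To see this, fix $d\geq0$ and
consider the nowhere zero $\sigma$ which are not good and for which
$H^0(L(e))\to S_{2e}$ has corank $d$. They have codimension at least
$d+N$, by lemma \ref{estimate} applied in degree $2e$ if $d>0$ and in
degree $2e-N-1$ if $d=0$. The sections $w$ of $(E/L)(e)$ lying over them
have the same codimension. By (\ref{affine}), the isotropic lifts of
such a $w$ to $E(e)$, if there are any, form an affine space of
dimension $h^0(L(e))-\dim S_{2e}+d$. Altogether they have dimension at
most
$$
h^0((E/L)(e))-(d+N)+h^0(L(e))-\dim S_{2e}+d=\dim Z-N .
$$
Thus $U'\to U_I$ and $Z'\to Z_I$ are $N$-connected.

\medskip
\noindent\textbf{Step 4.} \textit{The inclusion $Z'\to U'$ is
$N$-connected.}

Let $B\subset H^0((E/L)(e))$ be the set of $w$ whose image $\sigma$ is
good. By (\ref{affine}), both $Z'$ and $U'$ are open subsets of affine
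bundles over $B$. Fix $w\in B$ and an isotropic lift $v_0$. The fiber
of $U'$ over $w$ consists of the holomorphic sections $\beta$ of $L(e)$
such that $v_0+\beta$ has values in $Y_I$. The fiber of $Z'$ consists of
the holomorphic sections of $\SK_\sigma(e)$ with the same property.

By theorem \ref{linear} and step 2, each fiber maps by an $N$-connected
map to its $C^\infty$ analogue, and both maps are isomorphisms on
homotopy groups up to degree $N$, since the actual range is larger. The
two $C^\infty$ spaces are homotopy equivalent through the retraction
$\pi$. So the inclusion of fibers is $N$-connected, and lemma
\ref{micro} applies.

\medskip
We have shown that $Z'\to U'\to U_I\to\Gamma(Y_I)$ is $N$-connected.
This map is also the composition $Z'\to Z_I\to\Gamma_I\simeq\Gamma(Y_I)$,
whose first arrow is $N$-connected. Hence $Z_I\to\Gamma_I$ is
$N$-connected.
\end{proof}

\section{Proof of theorem \ref{cancel}}
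\label{seccancel}

In this section families are maps $E:K\to\SA(V)$. We write $E\simeq F$
if two of them are homotopic after a fixed identification of the
underlying $C^\infty$ bundles. A family over a sphere, possibly $S^0$,
is \textit{null} if it extends to the disc. The bundles $C$, $L$, $R$,
$W$ and $\Theta$ below do not depend on the parameter.

\begin{lemma}
\label{moves}
Let $E:K\to\SA(V)$ be a family.
\begin{enumerate}
\item If $\rk V\geq7k$, then for $e\gg0$ there is a family $E'$ with
$E\simeq E'\oplus H(\SO(-e))$.
\item If moreover $K$ is a sphere and $E\oplus C$ is null for some
orthogonal bundle $C$, then $E'$ can be chosen so that $E'\oplus C$ is
null.
\item Let $K$ be a sphere. Assume that $E\oplus H(\Theta)$ is null and
has rank at least $7k$, and that $\rk\Theta\geq k+n$. Then
$E\oplus H(\Theta')$ is null for some bundle $\Theta'$ of rank
$\rk\Theta-1$.
\end{enumerate}
\end{lemma}

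\begin{proof}
Take $N=\dim K+3$ and $e\gg0$. Choose $\iota\in\Gamma=\Gamma_e(V)$ and
a corresponding decomposition $V=V'\oplus H(\SO(-e))$. Consider the
space of pairs in $\SA(V)\times\Gamma$ for which the section is
holomorphic. It is a fiber bundle over $\Gamma$, since the action of
$\SG(V)$ on $\Gamma$ has local sections. Let $\SP(V)$ be its homotopy
fiber over $\iota$. By lemma \ref{split}, the natural map
$\SA(V')\to\SP(V)$ is a weak equivalence. Its composition with
$\SP(V)\to\SA(V)$ is the addition of $H(\SO(-e))$.

Let $\SP_K$ be the homotopy fiber of $Z_K\to\Gamma$ over $\iota$. It
maps to $\SP(V)$. Since $\Gamma_K=K\times\Gamma$, theorem \ref{segal}
shows that $\SP_K\to K$ is $N$-connected. So it has a section up to
homotopy, and the composition $K\to\SP_K\to\SP(V)\simeq\SA(V')$ is the
family $E'$ of (1).

For (2), let $D$ be a disc over which $E\oplus C$ extends. Use the same
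$\iota$ for $V\oplus C$. For $e\gg0$, an $N$-free section of $E_s$ is
$N$-free in $E_s\oplus C$. So $E'\oplus C$ is the composition
$$
K\too\SP_K\too\SP_D\too\SP(V\oplus C)\simeq\SA(V'\oplus C).
$$
It is null, because $\SP_D\to D$ is $N$-connected.

For (3), let $D$ be a disc over which $E\oplus H(\Theta)$ extends. By
lemma \ref{inside}, for $e\gg0$ we can choose $\iota\in H^0(\Theta(e))$
which is $N$-free in $H(\Theta)$, and hence in every
$E_s\oplus H(\Theta)$. This constant section defines a map $K\to\SP_D$,
which is null as before. The corresponding family of reductions is
$E\oplus H(\Theta/\SO(-e))$.
\end{proof}

We will also use the following fact. Let $L$ be a bundle, and let $R$
be a sum of $\rk L+n$ line bundles $\SO(-e_i)$ with $e_i\gg0$. A general
map $R\to L$ is surjective. Therefore, if $R'$ is its kernel,
\begin{equation}
\label{absorb}
H(R)\simeq H(L)\oplus H(R').
\end{equation}

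\begin{proof}[Proof of theorem \ref{cancel}]
Put $j=k+n$. Since $r-4j-2n\geq7k$, all the bundles to which we apply
lemma \ref{moves} have large enough rank.

\medskip
\noindent\textbf{Step 1.} \textit{If $E$ is a family over a sphere and
$E\oplus W$ is null, then $E$ is null.}

Adding a second copy of $W$, we see that $E\oplus H(W)$ is null. Part
(1) of the lemma, used $j$ times, gives
$$
E\simeq E'\oplus H(L),\qquad \rk L=j .
$$
So $E'\oplus H(L\oplus W)$ is null. Part (3), used $\rk W$ times, gives
a bundle $L_1$ of rank $j$ such that $E'\oplus H(L_1)$ is null. Part
(2), used $j+n$ times, gives
$$
E'\simeq E''\oplus H(R),\qquad E''\oplus H(L_1)\ \text{null},
$$
where $R$ is a sum of $j+n$ line bundles, as negative as we wish. By
(\ref{absorb}) we have $H(R)\simeq H(L_1)\oplus H(R')$. Hence
$$
E\simeq\big(E''\oplus H(L_1)\big)\oplus H(R'\oplus L),
$$
and this family is null.

\medskip
\noindent\textbf{Step 2.} \textit{Every map $F:K\to\SA(V\oplus H(W))$ is
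homotopic to a map into $\SA(V)\oplus H(W)$.}

Use part (1) of the lemma $\rk W+n$ times, and then (\ref{absorb}).
After a homotopy, all members of the family have $H(W)$ as a
holomorphic orthogonal summand, for one $C^\infty$ isometric embedding
of $H(W)$ in $V\oplus H(W)$. Such embeddings are the sections of a
bundle with fiber $\operatorname{O}(r+2\rk W)/\orth$, which is
$(r-1)$-connected. Since $r>2n$, a path in $\SG(V\oplus H(W))$ starting
at the identity moves our embedding to the standard one.

\medskip
\noindent\textbf{Step 3.} \textit{Base points.}

Step 1 gives injectivity on $\pi_0$ and on all homotopy groups. For
$E_0\in\SA(V)$, the constant rotations of $V\oplus V$ fix
$E_0\oplus E_0$. They show that the two maps $\SA(V)\to\SA(V\oplus V)$
given by
\begin{equation}
\label{rotation}
E\longmapsto E\oplus E_0,\qquad E\longmapsto E_0\oplus E
\end{equation}
are homotopic as based maps. Their images on $\pi_1$ commute with each
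other. By injectivity, $\pi_1(\SA(V),E_0)$ is abelian, and this holds
for every $V$ of rank at least $4^{n+3}$.

Now step 2, for a point and for a circle, shows that adding $H(W)$ is
surjective on $\pi_0$ and $\pi_1$. Free homotopy classes of spheres are
orbits of $\pi_1$, so it is also surjective on the higher homotopy
groups. Thus adding $W$ twice is a weak equivalence. The second
addition is injective on $\pi_*$ by step 1, so the first is a weak
equivalence.
\end{proof}

\medskip
\noindent\textbf{Example.}
We show that theorem \ref{cancel} can fail for every $r$ with
$2n\leq r\leq2^n-2$.

Let $X$ be a product of $n$ very general elliptic curves. Let $N_i$ be
the pullback of a line bundle of order two on the $i$-th factor,
regarded as an orthogonal bundle. Gabber proved that the cup product of
the corresponding classes in $H^1(X,\ZZ/2)$ is nonzero in the Galois
cohomology of $F=\CC(X)$ \cite[appendix]{CT}. So the generic fiber of
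$$
\Pi=\bigotimes_{i=1}^n(\SO\oplus N_i)
$$
is an anisotropic Pfister form. Since $r\geq2n$, there is a $C^\infty$
isomorphism $\Pi\cong V\oplus W$, with $\rk V=r$ and $W$ trivial of rank
$2^n-r\geq2$. Every bundle $E\oplus W$ is generically isotropic. By the
next lemma, the path component of $\Pi$ does not meet the image of
$\SA(V)$.

\begin{lemma}
The class of the generic fiber in the Witt group of $F$ is constant
along a path of orthogonal bundles.
\end{lemma}

\begin{proof}
This is the usual rigidity argument. The path is pulled back from a
connected scheme of finite type. So it is enough to compare the fibers
at two points $t_0$, $t_1$ of a smooth affine complex curve $T$, for a
nondegenerate form $\phi$ on $T_F$.

The generalized Jacobian of $T$ is divisible. So there is a rational
function $g$, equal to $1$ at the points at infinity, whose divisor is
$t_0-t_1$ modulo $2$. A theta characteristic on the completion of $T$
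gives a rational differential $\omega$ with even divisor. The form
$(\langle g\omega\rangle-\langle\omega\rangle)\otimes\phi$ has second
residues $\phi_{t_0}$ at $t_0$, $\phi_{t_1}$ at $t_1$, and zero
elsewhere. The sum of the residues vanishes \cite{GHKS}, and the Witt
group of $F$ is killed by $2$.
\end{proof}

\section{Proof of theorem \ref{oka}}
\label{secoka}

Let $h(K)$ be the Grothendieck group of concordance classes of families
of orthogonal bundles on $X$ over $K$. Forgetting the holomorphic
structure gives a map
$$
c:h(K)\too\KO(K\times X).
$$
Every family $F$ has a complement, that is, a family whose sum with $F$
is concordant to a constant one. Indeed, if $F'$ is the kernel of a
surjection $\SO(-a)^p\to F$, then
$F\oplus F\oplus H(F')\cong H(F\oplus F')$ is concordant to
$H(\SO(-a)^p)$. Hence every class is the difference of a family and a
constant family. Also, two families with the same class become
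concordant after adding a constant one. Gluing along such a
concordance shows that a class which vanishes on a subpolyhedron $K_0$
comes from $K/K_0$.

\begin{lemma}
\label{criterion}
Let $\rk V\geq4^{n+3}$.
\begin{enumerate}
\item If $c$ is surjective for $K$ a point, then $\SA(V)$ is nonempty.
\item If $c$ is surjective for $K=S^{j+1}$, then every family
$E:S^j\to\SA(V)$ whose class in $h(S^j)$ is constant is null.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $V\oplus W$ has a holomorphic structure for some holomorphic
$W$, and theorem \ref{cancel} applies.

In (2), for some constant $W$ the family $E\oplus W$ extends to a
family $F$ over the disc $D$. The underlying bundle of $F$ is identified
with $V\oplus W$ over $S^j\times X$. This defines a difference class
$\xi\in\KO(D\times X,S^j\times X)$. By hypothesis there is a family $G$
over $D$, equal to a constant $G_0$ on the boundary, whose difference
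class with $G_0$ is $-\xi$. Then $F\oplus G$ has difference class zero.
After adding a trivial bundle $W'$, its identification with
$V\oplus W\oplus G_0\oplus W'$ extends over $D\times X$. This means that
$E\oplus W\oplus G_0\oplus W'$ is null, and theorem \ref{cancel} applies
again.
\end{proof}

Let $\GW^i$ denote the shifted Grothendieck--Witt groups. They have
period $4$ in $i$. The groups $\GW^0$ and $\GW^2$ are the Grothendieck
groups of orthogonal and of symplectic bundles, modulo the relation
that a bundle with a Lagrangian subbundle $L$ equals $H(L)$.

For a functor $\Phi$ from $\CC$-algebras to abelian groups, let
$\overline{\Phi}(K)$ be the coequalizer of the two maps from
$\Phi(C(K\times[0,1]))$ to $\Phi(C(K))$. By the description of families
in section \ref{secstructures} and by lemma \ref{split},
\begin{equation}
\label{bar}
h(K)=\overline{\Phi}(K)\qquad\text{for }\Phi(A)=\GW^0(X_A).
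\end{equation}
We need two known results.
\begin{itemize}
\item For $X$ smooth and cellular, $\GW^0(X)\to\KO(X)$ is an
isomorphism (Zibrowius \cite{Zi}).
\item For every $\CC$-algebra $A$ there is a natural isomorphism
\begin{equation}
\label{bundleformula}
\GW^i(\PP^n_A)\cong
\GW^i(A)\oplus K_0(A)^{\lfloor n/2\rfloor}\oplus\GW^{i-n}(A),
\end{equation}
where the last summand is present only if $n$ is odd (Walter; see
Rohrbach \cite{Ro}).
\end{itemize}

\begin{lemma}
\label{onto}
If $X$ is cellular, then $c$ is bijective for $K$ a point and surjective
for $K$ a sphere.
\end{lemma}

\begin{proof}
The first statement follows from Zibrowius' theorem, because
$\GW^0(X)$ surjects onto $h(\mathrm{pt})$. It also gives the case of
$S^0$.

Let $A$ and $B$ be pointed spheres, and let
$\xi\in\KO((A\wedge B)\times X)$ vanish over the base point. We claim
that $\xi$ is in the image of $c$ if its pullback to $A\times B\times X$
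is. Let $x\in h(A\times B)$ map to this pullback. Replacing $x$ by
$x-x|_A-x|_B+x|_*$, we can assume that it vanishes on $A$ and on $B$.
Then it vanishes on $A\vee B$, so it comes from $A\wedge B$. The claim
follows, since the pullback from the smash product to the product is
injective in $\KO$-theory.

A family on $X\times\PP^1$ over $S^j$ gives a family on $X$ over
$S^j\times S^2$. Since $X\times\PP^1$ is cellular, the claim proves
surjectivity for all even $j$ by induction. For odd $j$ we have
$\KU^{-j}(X)=0$, and the Bott exact sequence gives
$\KO^{-j}(X)=\eta\cdot\KO^{1-j}(X)$. Here $\eta$ is the reduced class of
the M\"obius bundle on $S^1$. Tensoring families over $S^{j-1}$ with
this bundle, and using the claim, we obtain the odd case.
\end{proof}

\begin{lemma}
\label{bijective}
If $X=\PP^n$, then $c$ is bijective for $K$ a sphere.
\end{lemma}

\begin{proof}
By Swan's theorem, $\overline{K_0}(K)=\KU(K)$ and
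$\overline{\GW^i}(K)=\KO^{2i}(K)$ for $i=0,2$. On $\PP^1$ every
$\bar\partial$-operator is integrable. So concordance classes of
orthogonal or symplectic families on $\PP^1$ are just isomorphism
classes of topological bundles on $K\times S^2$. Formula
(\ref{bundleformula}) for $\PP^1$ then gives, for $i=0,2$,
$$
\KO^{2i}(K)\oplus\overline{\GW^{i-1}}(K)\cong
\KO^{2i}(K\times S^2)=\KO^{2i}(K)\oplus\KO^{2i-2}(K).
$$
These groups are finitely generated, so $\overline{\GW^i}(K)$ is
abstractly isomorphic to $\KO^{2i}(K)$ for every $i$. Now (\ref{bar})
and (\ref{bundleformula}) give
$$
h(K)\cong\KO(K)\oplus\KU(K)^{\lfloor n/2\rfloor}\oplus\KO^{-2n}(K),
$$
with the last summand only for $n$ odd. By Fujii's computation
\cite{Fu}, this group is isomorphic to $\KO(K\times\PP^n)$. A surjection
between isomorphic finitely generated abelian groups is bijective, so
lemma \ref{onto} finishes the proof.
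\end{proof}

\begin{proof}[Proof of theorem \ref{oka}]
By lemmas \ref{criterion} and \ref{onto}, $\SA(V)$ is nonempty and path
connected whenever $X$ is cellular. Let $E:S^j\to\SA(V)$ be a family
based at $E_0$, with $j\geq1$. Its underlying topological bundle is
constant.

If $X=\PP^n$, then the class of $E$ in $h(S^j)$ is constant by lemma
\ref{bijective}. So $E$ is null by lemma \ref{criterion}.

If $X$ is only cellular, the K\"unneth formula gives
$$
K_0(X_{C(S^j)})=K_0(X)\otimes K_0(C(S^j))=\KU(S^j\times X).
$$
So $E$ and $E_0$ have the same class in the first group. Hence
$E\oplus E\cong H(E)$ has constant class in $h(S^j)$, and it is null by
lemma \ref{criterion}. By (\ref{rotation}), its homotopy class is twice
that of $E\oplus E_0$. Theorem \ref{cancel} now shows that $2[E]=0$.
\end{proof}

\section{Stable orthogonal bundles}
\label{secstable}

We will see that the reductions $v^\perp/v$ of an arbitrary orthogonal
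bundle are stable, except for $v$ in a set of large codimension.

\begin{proposition}
\label{generic}
Fix $m\geq1$ and a family $F$ over $K$ of orthogonal bundles of rank
$r+2\geq7k$. For suitable $N$ and all $e\gg0$, there is an open subset
$Z_K^s\subset Z_K$ such that $Z^s_K\to\Gamma_K$ is $m$-connected and
$v^\perp/v$ is slope-stable for all $v\in Z_K^s$.
\end{proposition}

\begin{proof}
Choose a smooth curve $C\subset X$ of genus $g\geq m+2$ which is the
intersection of $n-1$ hypersurfaces of degree $a$. Let $p$ bound
$h^0(C,\bigwedge^2F_s\otimes\omega_C)$ for all $s\in K$. Take
$N\geq\max(na,\,p+m+1)$. Let $Z_K^s$ be the open set where
$E=v^\perp/v$ has stable restriction to $C$. Then $E$ is also stable on
a general curve of this kind, so it is slope-stable.

By theorem \ref{segal} and lemma \ref{micro}, it is enough to show that
the complement of $Z_K^s$ has codimension at least $m+1$ in each fiber
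$Z=Z_e^N(F_s)$. Put $\mathfrak{g}=\bigwedge^2F_s|_C$, the bundle of skew
endomorphisms.

Let $\xi$ be a nonzero section of $\mathfrak{g}\otimes\omega_C$. At a
point where $\xi\neq0$, its isotropic eigenvectors form a proper closed
subset of the isotropic cone. Evaluating at $N$ such points, we see
that the $v$ which are eigenvectors of $\xi$ along $C$ have codimension
at least $N$. So, after removing from $Z$ a subset of codimension at
least $N-p\geq m+1$, no $v$ is an eigenvector of any nonzero $\xi$.

We claim that at the remaining points the map $Z\to\Bun_{\orth}(C)$,
$v\mapsto E|_C$, is smooth. Let $\mathfrak{h}\subset\mathfrak{g}$ be the
annihilator of $v$. There are exact sequences on $C$
$$
0\to\mathfrak{h}\to\mathfrak{g}\to v^\perp(e)|_C\to0,\qquad
0\to\mathfrak{u}\to\mathfrak{h}\to\textstyle\bigwedge^2E|_C\to0,
$$
where $\mathfrak{u}$ is the subbundle with fibers $v\wedge v^\perp$. The
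Kodaira--Spencer map is the composition
$$
H^0(X,v^\perp(e))\too H^0(C,v^\perp(e))\too H^1(C,\mathfrak{h})\too
H^1(C,\textstyle\bigwedge^2E).
$$
The first arrow is surjective by the Koszul resolution of $\SO_C$,
since $N\geq na$ gives $H^i(v^\perp(e-ia))=0$ for $1\leq i\leq n-1$. The
image of the second arrow is the kernel of
$H^1(\mathfrak{h})\to H^1(\mathfrak{g})$. The third arrow is surjective
and kills the image of $H^1(\mathfrak{u})$. So it is enough to know that
$H^1(\mathfrak{u})\to H^1(\mathfrak{g})$ is surjective. By Serre duality,
its cokernel is dual to the space of
$\xi\in H^0(\mathfrak{g}\otimes\omega_C)$ with
$\langle\xi v,v^\perp\rangle=0$. This equation says that $v$ is an
eigenvector of $\xi$, so $\xi=0$. The claim is proved.

A bundle on $C$ which is not stable has an isotropic subbundle of some
rank $i$ and degree $d\geq0$. Let $P\subset\orth$ be the stabilizer of
an isotropic $i$-plane. By Riemann--Roch, the corresponding $P$-bundles
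form a stack of dimension $(g-1)\dim P-(r-i-1)d$. The smooth stack
$\Bun_{\orth}(C)$ has dimension $(g-1)\dim\orth$. So the bundles which
are not stable have codimension at least $g-1\geq m+1$, and the same
holds for their preimage under a smooth map.
\end{proof}

\begin{proof}[Proof of theorem \ref{stable}]
For (1), choose $E\in\SA(V)$ and apply proposition \ref{generic} to
$F=E\oplus H(\SO)$, with $K$ a point.

For (2), we can assume $m\geq1$. Put $\SG=\SG(V\oplus H(\SO))$. The
space $B\SG$ is a component of a mapping space, with polycyclic
fundamental group and finitely generated higher homotopy groups. So it
has a CW model with finite skeleta, and there is an $m$-connected map
$K\to B\SG$ from a compact polyhedron. By theorem \ref{oka} and
(\ref{fibration}), this map classifies a family $F$ of holomorphic
orthogonal bundles.

The group $\SG$ acts transitively on the connected space
$\Gamma=\Gamma_e(V\oplus H(\SO))$, and the stabilizer of a point retracts
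onto $\SG(V_e)$. Hence $\Gamma_{h\SG}\simeq B\SG(V_e)$. The map
$\Gamma_K\to\Gamma_{h\SG}$ is the pullback of $K\to B\SG$ along a
fibration, so it is $m$-connected. By proposition \ref{generic}, for
$e\gg0$ the composition
$$
Z_K^s\too\Gamma_K\too B\SG(V_e)\simeq\Map(\PP^n,B\orth)_{V_e}
$$
is $m$-connected. It classifies the family of slope-stable bundles
$v^\perp/v$, so it factors through a component of $\Bun^s(V_e)$. This
gives the surjectivity on homotopy and homology groups.
\end{proof}

\end{document}
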